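\documentclass[10pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{que}[thm]{Question}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{C}\mathrm{P}}
\newcommand{\HP}{\mathbb{H}\mathrm{P}}
\newcommand{\Sph}{\mathrm{S}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Positive Einstein metrics and Pontryagin numbers]{Positive Einstein metrics, projective bundles and unbounded Pontryagin numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the cobordism type of Einstein manifolds of positive scalar curvature. We construct such metrics on highly twisted projective bundles over K\"ahler--Einstein manifolds. It follows that the multiples of the signature are the only linear combinations of Pontryagin numbers of positive Einstein manifolds that can be bounded in terms of the Betti numbers. In the spin case, any such combination factors through the elliptic genus.
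\end{abstract}
\maketitle

\section{Introduction}

How far an Einstein metric restricts the topology of a closed manifold is a classical problem. In dimension four the Hitchin--Thorpe inequality $|p_1[M]|\leq 2\chi(M)$ bounds the only Pontryagin number by the Euler characteristic, and it has long been asked whether anything of this kind survives in higher dimensions (see \cite{Bes87}). This article treats the problem for \emph{positive} Einstein manifolds, that is, closed connected Einstein manifolds of positive scalar curvature.

The classical examples suggest finiteness. Fano manifolds form finitely many families in each dimension \cite{KMM92}, and a homogeneous space with a nonzero Pontryagin number has an isotropy group of maximal rank. The infinite families of torus bundles of Wang and Ziller \cite{WZ90} are nullbordant. The Einstein metrics on projective bundles in \cite{BB82, KS86, PP87, WW98} require the twisting to be bounded in terms of the first Chern class of the base.

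Very recently, Ozuch \cite{Ozu26} and Chu and Stern \cite{CS26} found positive Einstein four-manifolds with arbitrarily large second Betti number. See \cite{CS26} for references to independent work of Li--Sun and Broder--Lafuente. However, the Pontryagin numbers of a product of four-manifolds are still controlled by its Betti numbers. To our knowledge, this holds for all positive Einstein manifolds known so far. We show that it fails in general.

\begin{thm}\label{types}
For each $k\geq2$ there is an infinite sequence of simply connected positive Einstein $4k$-manifolds with isomorphic integral homology groups, whose rational cobordism classes are indecomposable and pairwise distinct. For $k\geq3$ the manifolds can be chosen to be spin.
\end{thm}

Both bounds on $k$ are sharp. The signature determines the rational cobordism class in dimension $4$, and it does so for spin manifolds of positive scalar curvature in dimension $8$, since their $\hat A$-genus vanishes.

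An inequality of Hitchin--Thorpe type, linear or not, would in particular give a bound by a function of the Betti numbers. This leads to the following form of the problem.

\begin{que}\label{question}
Which linear combinations of Pontryagin numbers are bounded, on oriented positive Einstein $4k$-manifolds, by a function of the Betti numbers?
\end{que}

The signature has this property. Our main result shows that nothing else does, and so answers Question \ref{question} in all dimensions.

\begin{thm}\label{main}
Let $f\colon\Omega^{\mathrm{SO}}_{4k}\otimes\Q\to\Q$ be linear.
\begin{enumerate}
\item If $f$ is not a multiple of the signature, then $f$ is unbounded on a sequence of simply connected positive Einstein manifolds with isomorphic integral homology groups.
\item If $f$ does not factor through the elliptic genus, then the manifolds can be chosen to be spin.
\end{enumerate}
\end{thm}

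We do not decide whether the signature can be bounded by the Euler characteristic alone, nor whether the whole elliptic genus is bounded by the Betti numbers in the spin case.

For nonnegative sectional curvature, the corresponding statements are due to Dessai and Tuschmann \cite{DT07} and Kotschick \cite{Kot10} in the oriented case, and to Herrmann and Weisskopf \cite{HW14} and Hsiao and Kotschick \cite{HK21} in the spin case. For the cobordism type of spin manifolds of positive Ricci curvature see \cite{HH26}. We take from \cite{HW14} and its predecessors the idea of twisting a projective bundle by a parameter $c$, so that its Pontryagin numbers become polynomials in $c$. The new point is that these bundles carry Einstein metrics as soon as $c$ is large.

\begin{thm}\label{einstein}
Let $B$ be a positive K\"ahler--Einstein manifold, let $L$ be a holomorphic line bundle such that $c_1(L)$ is a nonzero real multiple of $c_1(B)$, and let $a\geq1$. For all sufficiently large integers $c$, the manifold
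\[M_c=P(L^c\oplus\C^{a+1})\]
admits a Hermitian metric which is Einstein with positive scalar curvature.
\end{thm}

This includes the families $X^{12}_c$ and $Z^{20}_c$ of \cite{HW14}. For large $c$ the manifolds $M_c$ are not Fano, whereas a compact complex surface with such a metric must be \cite{LeB97}. The proof also gives the following.

\begin{cor}\label{collapse}
\leavevmode
\begin{enumerate}
\item For $m\geq2$, the manifolds $\Sph^2\times\CP^m$ and $\Sph^2\times\Sph^{2m}$ carry metrics with $\Ric=2g$ and arbitrarily small volume. In particular, each has infinitely many nonhomothetic Einstein metrics.
\item There are infinitely many pairwise nonhomeomorphic, simply connected, positive Einstein manifolds with the homology of $\Sph^2\times\Sph^2\times\Sph^2$.
\end{enumerate}
\end{cor}

For large $c$, our metrics are locally close to the product of a Sasaki--Einstein circle bundle over $B$ with the sine cone over $\CP^a$. The two tips of the cone are resolved by the Ricci-flat Taub--NUT and Taub--bolt metrics of \cite{BB82, PP87}. Shooting along a sine cone with Ricci-flat tips is the method of B\"ohm \cite{Boh98}, whose infinite families arise from an oscillation that occurs only in low dimensions. Here the small parameter is instead the length of a circle, which collapses under large twisting as in \cite{WZ90}. Resolving a collapsing circle by spaces of Taub--NUT type is familiar from \cite{Fos19}.

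Section 2 computes the cobordism classes of the bundles and studies the Einstein equation on them. The theorems are deduced in Section 3.

\section{Projective bundles over K\"ahler--Einstein manifolds}

Let $B$, $L$, $a$ and $M_c$ be as in Theorem \ref{einstein}, and put $b=\dim_\C B\geq1$. The Fano manifold $B$ is simply connected, and hence so is $M_c$. By the Leray--Hirsch theorem, $M_c$ has the homology groups of $B\times\CP^{a+1}$.

\subsection{Cobordism type of the families}

Let $Q(x)=1+q_1x^2+q_2x^4+\dots$ have indeterminate coefficients, and let $\K$ be the associated multiplicative sequence in the Pontryagin classes. By Thom's theorem \cite{MS74}, the map $[M]\mapsto\langle\K(TM),[M]\rangle$ identifies $\Omega=\Omega^{\mathrm{SO}}_*\otimes\Q$ with $\Q[q_1,q_2,\dots]$, where $q_m$ has degree $4m$. The coefficient of $q_m$ in $[M^{4m}]$ is the Milnor number $s_m[M]$.

Write $\pi\colon M_c\to B$ for the projection, $x=c\cdot c_1(L)$ and $y=c_1(\mathcal O(1))$. Then
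\begin{equation}\label{tangent}
TM_c\oplus\C\cong\pi^*TB\oplus\big(\mathcal O(1)\otimes(L^c\oplus\C^{a+1})\big),\qquad (y+x)y^{a+1}=0.
\end{equation}
The fibre integral of a polynomial $P(x,y)$ is the sum of the residues in $y$ of $P/((y+x)y^{a+1})$. Indeed, both operations vanish on multiples of the relation and agree on $1,y,\dots,y^{a+1}$. This formula defines elements $D_j\in\Omega$ of degree $2(a+1+j)$, depending only on $a$ and $j$, with
\[\pi_*\big(Q(y+x)Q(y)^{a+1}\big)=\sum_{j\geq0}D_jx^j.\]

\begin{lem}\label{class}
We have
\[[M_c]=\sum_{j=0}^b c^j\,D_j\cdot\big\langle c_1(L)^j\K(TB),[B]\big\rangle.\]
If $a+1+j=2m$, the coefficient of $q_m$ in $D_j$ is $2m+1$ for $a=1$, and $(2m+1)(m-2)$ for $a=2$.
\end{lem}

\begin{proof}
The first claim follows from \eqref{tangent}. The second follows from
\[\pi_*\big((y+x)^{2m}+(a+1)y^{2m}\big)=\Big(\binom{2m-1}{a}+(-1)^j(a+1)\Big)x^j.\qedhere\]
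\end{proof}

We use two facts about the elliptic genus $\phi$, both from Ochanine \cite{Och87}. It maps $\Omega$ onto the polynomial ring in $\phi(\CP^2)$ and $\phi(\HP^2)$, and it vanishes on the projectivization of every complex vector bundle of even rank over a closed oriented manifold.

\begin{lem}\label{span}
Let $a\in\{1,2\}$ and $k\geq2$, and let $f\colon\Omega^{\mathrm{SO}}_{4k}\otimes\Q\to\Q$ be linear. Suppose that $f([M_c])$ is independent of $c$ whenever $B$ is a product of complex projective spaces with $b=2k-a-1$ and $L=K_B^{-1}$. If $a=1$, then $f$ is a multiple of the signature. If $a=2$, then $f$ factors through $\phi$.
\end{lem}

\begin{proof}
Let $I\subset\Omega$ be the ideal generated by the $D_j$ with $j\geq1$. Fix $j\geq1$ with $a+1+j=2m\leq2k$. As $p_J$ runs through the Pontryagin monomials of degree $4(k-m)$, the classes $c_1^jp_J$ are linearly independent polynomials in the Chern classes. The Chern numbers are linearly independent on products of projective spaces \cite[\S16]{MS74}. Hence the elements $\langle c_1(B)^j\K(TB),[B]\rangle$ span $\Omega$ in degree $4(k-m)$. By Lemma \ref{class}, $f$ vanishes on $I$ in degree $4k$.

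For $B=\CP^j$ and $L=\mathcal O(1)$, the element $D_j$ is the coefficient of $c^j$ in $[M_c]$. The signature of $M_c$ is bounded in $c$, so the signature vanishes on $I$. If $a=2$, then $\phi$ vanishes on $I$ by Ochanine's theorem.

On the other hand, Lemma \ref{class} shows that $\Omega/I$ is generated by $q_1$ if $a=1$, and by $q_1,q_2$ if $a=2$. Comparing dimensions in each degree, we see that $I$ is the kernel of the signature in the first case and the kernel of $\phi$ in the second.
\end{proof}

\subsection{The Einstein equation on the families}

Normalize the Fubini--Study metric on $\CP^a$ and the metric on $B$ by $\Ric=2(a+1)g_{FS}$ and $\Ric=2(b+1)g_B$. Give $L$ a Hermitian metric whose curvature is proportional to the K\"ahler form $\omega_B$. The unit sphere bundle $\Sigma$ of $E=\mathrm{Hom}(L^c,\C^{a+1})$ is a principal circle bundle over $P(E)=\CP^a\times B$. Its connection form $\eta$, of period $2\pi$, satisfies
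\[d\eta=2\omega_{FS}\pm2\eps^{-1}\omega_B,\]
where $\eps$ is a fixed positive multiple of $1/c$. On $(0,t_*)\times\Sigma$ we consider the metrics
\[g=dt^2+\ell^2\eta^2+h^2g_{FS}+e^{2u_2}g_B,\qquad \ell=\eps e^{u_1},\]
where $h>0$ and $u=(u_1,u_2)$ are functions of $t$. We use two ways of closing up at $t=0$.
\begin{itemize}
\item The end is a \emph{nut} if $\ell$ and $h$ extend to smooth odd functions with $\ell'(0)=h'(0)=1$, and $u_2$ extends to a smooth even function. Then $g$ extends smoothly over a copy of $B$.
\item The end is a \emph{bolt} if $\ell$ extends to a smooth odd function with $\ell'(0)=1$, and $\log h$ and $u_2$ extend to smooth even functions. Then $g$ extends smoothly over a copy of $\CP^a\times B$.
\end{itemize}
The same terms apply at $t_*$, in the variable $t_*-t$.

Suppose there is a nut at $0$ and a bolt at $t_*$, and let $R>0$ solve $R'=R/\ell$. Near the ends, $R$ and $1/R$ are odd functions of $t$ and $t_*-t$ respectively, with nonzero derivative. So the map $(t,\xi)\mapsto R(t)\xi\in E$ turns $g$ into a smooth metric on $M_c=E\cup P(E)$. It is Hermitian because $dt^2+\ell^2\eta^2=\ell^2((dR/R)^2+\eta^2)$. Likewise, two nuts give the sphere bundle $\Sph(E\oplus\R)$, and two bolts give the $\Sph^2$-bundle over $\CP^a\times B$ associated with $\Sigma$.

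The Ricci tensor of $g$ is diagonal (cf.\ \cite{WW98}). In the directions tangent to $\Sigma$, the equation $\Ric=2b\,g$ reads
\begin{equation}\label{E}
\begin{aligned}
(\log h)''+H(\log h)'&=\frac{2(a+1)}{h^2}-\frac{2\ell^2}{h^4}-2b,\\
u''+Hu'&=\Big(\frac{2a\ell^2}{h^4},\,0\Big)+F(u),
\end{aligned}
\end{equation}
where $H=2ah'/h+u_1'+2bu_2'$ and
\[F(u)=\big(2be^{2u_1-4u_2}-2b,\;\;2(b+1)e^{-2u_2}-2e^{2u_1-4u_2}-2b\big).\]
For a solution of \eqref{E}, the remaining component $N=\Ric(\partial_t,\partial_t)-2b$ is
\begin{equation}\label{N}
\begin{aligned}
N={}&H^2-2a(h'/h)^2-(u_1')^2-2b(u_2')^2-\frac{4a(a+1)}{h^2}+\frac{2a\ell^2}{h^4}\\
&-4b(b+1)e^{-2u_2}+2be^{2u_1-4u_2}+4b(a+b).
\end{aligned}
\end{equation}
Differentiation gives $N'=-2HN$, so $(\ell h^{2a}e^{2bu_2})^2N$ is constant. Near a nut or a bolt the metric is smooth and $N$ is bounded. Thus every solution of \eqref{E} with such an end has $N\equiv0$ and is Einstein.

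The system \eqref{E} also makes sense for $\eps=0$, where $\ell=0$. It then has the solution
\begin{equation}\label{sine}
u=0,\qquad h=\frac\gamma\rho\sin(\rho t),\qquad\text{with}\quad \gamma=\sqrt{\frac{2(a+1)}{2a-1}},\quad\rho=\sqrt{\frac ba}.
\end{equation}
This is the sine cone that we will resolve.

\subsection{Solutions near the ends}

We need the classical theorem of Briot and Bouquet in the following form.

\begin{lem}\label{BB}
Let $G(\tau,V,\mu)$ and $V_0(\mu)$ be real analytic, with $G(0,V_0(\mu),\mu)=0$. Suppose that the eigenvalues of $A=\partial_VG(0,V_0(\mu),\mu)$ at $\mu=0$ are real and nonpositive. Then
\[\tau\frac{dV}{d\tau}=G(\tau,V,\mu),\qquad V(0)=V_0(\mu)\]
has a solution which is analytic in $(\tau,\mu)$ near $(0,0)$. Any solution for small $\tau>0$ with $V-V_0(\mu)=O(\tau)$ agrees with it.
\end{lem}

\begin{proof}
We may assume $V_0=0$. Write $G=AV+G_1$, so that $G_1=O(|\tau|+|V|^2)$ and $\partial_VG_1=O(|\tau|+|V|)$. For small complex $\mu$ we have $\|s^{-A}\|=O(s^{-1/2})$, uniformly on $0<s\leq1$. The solutions with $V=O(\tau)$ are therefore the fixed points of
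\[V(\tau)\longmapsto\int_0^1s^{-A}\,G_1(s\tau,V(s\tau),\mu)\,\frac{ds}s.\]
For large $C$ and small $\tau_0$, this is a contraction of the ball of radius $C$ for the norm $\sup_{|\tau|\leq\tau_0}|V(\tau)|/|\tau|$. This holds for holomorphic functions of $(\tau,\mu)$, which gives existence, and for continuous functions of $\tau\in[0,\tau_0]$, which gives uniqueness.
\end{proof}

Rescale by $t=\eps T$, $h=\eps\hat h$ and $\ell=\eps\hat\ell$, so that $\hat\ell=e^{u_1}$. The \emph{rescaled system} has the form \eqref{E} in $T,\hat h,\hat\ell$, with the terms $-2b$ and $F(u)$ multiplied by $\eps^2$. At $\eps=0$ it has explicit solutions \cite{BB82, PP87}, which we now recall.

Put $r_0=1$ for a nut and $r_0=a+1$ for a bolt, and let
\[W(r)=\frac{2(a+1)\,r}{(r^2-1)^a}\int_{r_0}^r\frac{(s^2-1)^a}{s^2}\,ds.\]
This is a rational function, positive for $r>r_0$, with $W(r_0)=0$, $W_r(r_0)=2$ and $W(\infty)=\gamma^2$. It satisfies
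\begin{equation}\label{W}
rW_r+\Big(\frac{2ar^2}{r^2-1}-1\Big)W=2(a+1),\qquad W_{rr}+\frac{2ar}{r^2-1}W_r=\frac{4aW}{(r^2-1)^2}.
\end{equation}
Let $r(T)=r_0+T^2/2+\dots$ be the even analytic solution of $r_{TT}=W_r/2$. Then $r_T^2=W$, and $r\to\infty$ as $T\to\infty$. Set
\[\hat\ell=r_T,\qquad\hat h=\sqrt{r^2-1},\qquad u_2=\text{const}.\]
The operator $\partial_T^2+H\partial_T$ becomes $(r^2-1)^{-a}\partial_r(r^2-1)^aW\partial_r$. Hence the identities \eqref{W} are exactly the rescaled equations for $\hat h$ and $u_1$ at $\eps=0$. The end $T=0$ is a nut or a bolt, according to the choice of $r_0$.

Given $v=(v_1,v_2)\in\R^2$, take $u_2=v_2$ and replace $(\hat\ell,\hat h)(T)$ by $\lambda(\hat\ell,\hat h)(T/\lambda)$ with $\lambda=e^{v_1}/\gamma$. We call the result the \emph{model with parameter $v$}. Since $W_r=O(r^{-2})$, it satisfies
\begin{equation}\label{asym}
\hat h_T\to\gamma,\qquad\hat h\,u_T\to0,\qquad\hat\ell/\hat h\to0,\qquad u\to v\qquad(T\to\infty),
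\end{equation}
locally uniformly in $v$.

\begin{lem}\label{ends}
For either type of end, the models extend to a family of solutions of the rescaled system with that type of end. The family is defined on a fixed interval $(0,T_0]$ and depends analytically on $(v,\eps)$ near $(0,0)$.
\end{lem}

\begin{proof}
Put $\tau=T^2$ and let a dot denote $d/d\tau$.

For a bolt, write $\hat\ell=Te^\alpha$, $\hat h=e^\beta$ and $\sigma=\alpha+2a\beta+2bu_2$. The left-hand sides of the three equations are
\[4\tau\ddot\beta+4\dot\beta+4\tau\dot\sigma\dot\beta,\qquad 4\tau\ddot\alpha+4\dot\alpha+2\dot\sigma+4\tau\dot\sigma\dot\alpha,\qquad4\tau\ddot u_2+4\dot u_2+4\tau\dot\sigma\dot u_2.\]
The right-hand sides are analytic in $\tau,\alpha,\beta,u_2,\eps$. We obtain a system $\tau\dot V=G$ for $V=(\alpha,\beta,u_2,\dot\beta,\dot u_2,\dot\alpha)$. At $\tau=0$ the matrix $\partial_VG$ is triangular with diagonal $0,0,0,-1,-1,-\frac32$, and the equation $G=0$ determines the last three entries of $V$ analytically from the first three and $\eps$. We take the first three from the model and apply Lemma \ref{BB}.

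For a nut, write $\hat h=Te^{\tau\beta}$ and $\hat\ell=\hat he^{\tau\alpha}$, and put $\psi=\beta+\tau\dot\beta$. The system becomes
\begin{align*}
\tau\ddot u_2&=-(a+1)\dot u_2+\tfrac12\eps^2\big((b+1)e^{-2u_2}-b\big)+O(\tau),\\
\tau\dot\beta&=\psi-\beta,\\
\tau\dot\psi&=-(2a+\tfrac32)\psi-a\beta-\tfrac32\alpha-b\dot u_2-\tfrac12b\eps^2+O(\tau),\\
\tau\ddot\alpha&=-(a+3)\dot\alpha+\alpha\big(a\alpha-2(a+1)\beta-(2a+1)\psi-2b\dot u_2\big)\\
&\qquad+\tfrac12b\eps^2e^{-4u_2}+O(\tau).
\end{align*}
Here $O(\tau)$ stands for $\tau$ times an analytic function of $\tau$, $\eps$ and $V=(\alpha,u_2,\dot u_2,\beta,\psi,\dot\alpha)$. The last line is the difference of the equations for $u_1$ and $\log\hat h$, after cancelling $4(a+1)\alpha$ on both sides and dividing by $4\tau$. At $\tau=0$ the matrix $\partial_VG$ is block triangular with eigenvalues
\[0,\quad0,\quad-(a+1),\quad-\tfrac32,\quad-(2a+1),\quad-(a+3),\]
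and $G=0$ determines the last four entries of $V$ analytically from the first two and $\eps$. We take the first two from the model and apply Lemma \ref{BB} again.

In both cases the solution for $\eps=0$ is the model, by uniqueness.
\end{proof}

For $\eps>0$ we scale back and continue these solutions as solutions of \eqref{E}. We call them the \emph{nut and bolt solutions} with parameters $(v,\eps)$.

\subsection{Convergence to the cone}

The quantities $X=h'$, $Y=hu'\in\R^2$ and $Z=\ell/h$ are unchanged by the rescaling. Where $X>0$ we can use $h$ as the independent variable. With $\Gamma=(2a-1)X+Y_1+2bY_2$, the system \eqref{E} becomes
\begin{equation}\label{cone}
\begin{aligned}
Xh\frac{dX}{dh}&=2(a+1)-\Gamma X-2Z^2-2bh^2,&\qquad Xh\frac{dZ}{dh}&=(Y_1-X)Z,\\
Xh\frac{dY}{dh}&=-\Gamma Y+(2aZ^2,0)+h^2F(u),& Xh\frac{du}{dh}&=Y.
\end{aligned}
\end{equation}
The parameter $\eps$ no longer appears. For $w=(X-\gamma,Y,Z)$ small and $|u|\leq1$ we have
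\[h\frac{dw}{dh}=Aw+O(|w|^2+h^2),\]
where $A$ is a constant triangular matrix with diagonal entries $-2(2a-1)$, $-(2a-1)$, $-(2a-1)$ and $-1$.

By Lemma \ref{BB} with $\tau=h$, there are $\nu,h_0>0$ and solutions of \eqref{cone} with $(w,u)=(0,v)$ at $h=0$, which are analytic in $h\in[0,h_0]$ and $|v|\leq\nu$. We call them the \emph{conical solutions}. The lemma also applies to the subsystem $Z=0$, so they have $Z\equiv0$ and solve \eqref{E} with $\eps=0$. For $v=0$ we recover \eqref{sine}.

\begin{lem}\label{conv}
After decreasing $\nu$ and $h_0$, the following holds for small $\eps>0$ and $|v|\leq\nu$. The nut solution and the bolt solution with parameters $(v,\eps)$ reach $h=h_0$. Their data $(h',u,u')$ at the first such time are continuous in $v$, and as $\eps\to0$ they converge uniformly to the data of the conical solution with parameter $v$. Up to that time, $u_1$ and $u_2$ are bounded above independently of $v$ and $\eps$.
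\end{lem}

\begin{proof}
Choose an inner product with $\langle Aw,w\rangle\leq-\frac34|w|^2$. There are $\delta_0,\kappa>0$ such that $X\geq\gamma/2$ and
\begin{equation}\label{ineq}
h\frac{d|w|}{dh}\leq-\frac12|w|+\kappa h^2,\qquad\Big|h\frac{du}{dh}\Big|\leq\kappa|w|,
\end{equation}
as long as $0<|w|\leq\delta_0$, $|u|\leq1$ and $h\leq1$. Note that $w\neq0$ for $\eps>0$, because $Z>0$. We arrange that $\nu\leq\frac14$, $h_0\leq1$, $\kappa h_0^2<\delta_0/2$ and $\kappa^2h_0^2\leq\frac14$.

Let $0<\delta\leq\delta_0/2$ with $(1+2\kappa)\delta\leq\frac14$. By \eqref{asym} there is a time $T_1$ at which all models with $|v|\leq\nu$ satisfy $|w|<\delta/2$ and $|u-v|<\delta/2$. By Lemma \ref{ends} and continuous dependence on $[T_0,T_1]$, the solutions with small $\eps$ exist up to $T_1$ and satisfy $|w|<\delta$ and $|u-v|<\delta$ there. Up to that time $h=O(\eps)$, and $u_1,u_2$ are uniformly bounded above.

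Let $h_1=O(\eps)$ be the value of $h$ at $T_1$. Integrating \eqref{ineq} gives
\begin{equation}\label{est}
|w(h)|\leq\delta\sqrt{h_1/h}+\kappa h^2,\qquad|u(h)-v|\leq(1+2\kappa)\delta+\kappa^2h^2.
\end{equation}
For $h\leq h_0$ these bounds imply $|w|<\delta_0$ and $|u|<1$. So the solution continues up to $h_0$, and \eqref{est} holds on $[h_1,h_0]$. Since $X>0$, the data at $h_0$ are continuous in $v$.

Now let $\eps_i\to0$ and $v_i\to v$. By \eqref{cone} and \eqref{est}, a subsequence of the solutions converges locally uniformly on $(0,h_0]$ to a solution of \eqref{cone}. As $\delta$ can be taken arbitrarily small, the limit satisfies $|w|\leq\kappa h^2$ and $|u-v|\leq\kappa^2h^2$. By Lemma \ref{BB} it is the conical solution with parameter $v$. Since the conical solutions are continuous in $v$, this proves uniform convergence.
\end{proof}

Along \eqref{sine} we have $h''<0$, and $h'$ changes sign at $t_0=\pi/(2\rho)$. Hence, for small $v$, the conical solution continues as a solution of \eqref{E} to a first zero of $h'$, which depends smoothly on $v$. Let $\Phi_0(v)\in\R^4$ be the value of $(u,u')$ at this zero, and put $\iota(u,u')=(u,-u')$.

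\begin{lem}\label{trans}
The map $\Psi_0(v,\tilde v)=\Phi_0(v)-\iota\Phi_0(\tilde v)$ vanishes at the origin of $\R^4$, and its derivative there is invertible.
\end{lem}

\begin{proof}
Since $u\equiv0$ along \eqref{sine}, we have $\Phi_0(0)=0$. For the same reason, the variations of $h$ and of the time parameter do not affect the variation $U$ of $u$. Thus $D\Phi_0(0)v=(U(t_0),U'(t_0))$, where
\[U''+2a\rho\cot(\rho t)\,U'=DF(0)\,U,\qquad \lim_{t\to0}U(t)=v.\]
The matrix
\[DF(0)=\begin{pmatrix}4b&-8b\\-4&4-4b\end{pmatrix}\]
has the eigenvalues $\mu=-4b$ and $\mu=4(b+1)$. On each eigenline, and in the variable $\theta=\rho t$, we obtain the equation for a radial eigenfunction of the Laplacian on the unit sphere $\Sph^{2a+1}$, with eigenvalue $-\mu/\rho^2$. Its bounded solution $U_\mu$ with $U_\mu(0)=1$ is smooth at the pole.

If $U_\mu(t_0)=0$ or $U_\mu'(t_0)=0$, then reflection in the equator extends $U_\mu$ to an eigenfunction on the whole sphere. But the spectrum of the sphere begins with $0$, $2a+1$, $4a+4$, while $-\mu/\rho^2$ is either negative or equal to $4a$. As $2a+1<4a<4a+4$, neither value vanishes.

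On the two copies of the eigenline, the derivative of $\Psi_0$ is
\[(s,\tilde s)\longmapsto\big(U_\mu(t_0)(s-\tilde s),\;U_\mu'(t_0)(s+\tilde s)\big),\]
which is therefore invertible.
\end{proof}

\section{Proofs of the theorems}

We first match two of the solutions from Section 2 at a zero of $h'$. The statements on Pontryagin numbers then follow from Lemmas \ref{class} and \ref{span}.

\begin{proof}[Proof of Theorem \ref{einstein}]
Choose a type, nut or bolt, for each of the two ends. After decreasing $\nu$, Lemma \ref{conv} and continuous dependence for \eqref{E} show that the corresponding solutions reach a first zero of $h'$ beyond $h=h_0$ when $\eps$ is small. Let $\Phi_\eps(v)$ and $\tilde\Phi_\eps(v)$ be the values of $(u,u')$ there. Both maps are continuous on $|v|\leq\nu$ and converge uniformly to $\Phi_0$.

By Lemma \ref{trans}, $\Psi_0$ has Brouwer degree $\pm1$ on a small ball around the origin. So for every sufficiently small $\eps>0$, the map $\Phi_\eps(v)-\iota\tilde\Phi_\eps(\tilde v)$ has a zero $(v,\tilde v)$ in this ball.

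Reverse the time in the second solution, which preserves \eqref{E}. The two solutions then have the same values of $u$ and $u'$ at their zeros of $h'$. Both satisfy $N=0$, so by \eqref{N} they also have the same value of
\[\frac{4a(a+1)}{h^2}-\frac{2a\eps^2e^{2u_1}}{h^4}.\]
For small $\eps$ this is strictly decreasing in $h\geq h_0$. Hence the values of $h$ agree as well, and the two pieces form a single solution of \eqref{E} on an interval $(0,t_*)$ with the chosen ends.

For all large $c$ we thus obtain a smooth metric with $\Ric=2b\,g$. With one nut and one bolt, it is a Hermitian metric on $M_c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For $k=1$ there is nothing to prove, so let $k\geq2$. Take $a=1$ in the first case and $a=2$ in the second. By Lemma \ref{span}, there is a product $B$ of complex projective spaces such that, for $L=K_B^{-1}$, the polynomial $c\mapsto f([M_c])$ is not constant.

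A product of suitably scaled Fubini--Study metrics on $B$ is K\"ahler--Einstein. By Theorem \ref{einstein}, the manifolds $M_c$ are positive Einstein for large $c$. They are simply connected and have the same homology groups, while $|f([M_c])|\to\infty$.

For $a=2$, formula \eqref{tangent} gives $c_1(M_c)=(1+c)\pi^*c_1(B)+4y$. So $M_c$ is spin when $c$ is odd.
\end{proof}

\begin{proof}[Proof of Theorem \ref{types}]
Take $a=1$, $B=\CP^{2k-2}$ and $L=\mathcal O(1)$. By Lemma \ref{class},
\[s_k[M_c]=(2k+1)\,c^{2k-2}.\]
For $k\geq3$ we may instead take $a=2$ and $B=\CP^{2k-3}$. Then $M_c$ is spin for even $c$, and
\[s_k[M_c]=(2k+1)(k-2)\,c^{2k-3}.\]
In both cases the Milnor numbers are nonzero and distinct for $c>0$. So the classes are indecomposable and distinct, and Theorem \ref{einstein} provides the metrics.
\end{proof}

\begin{proof}[Proof of Corollary \ref{collapse}]
Let $B=\CP^1$ and $L=\mathcal O(1)$, so that the metrics constructed above have $\Ric=2g$.

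(1) The volume is a fixed multiple of $\eps\int_0^{t_*}e^{u_1+2u_2}h^{2a}\,dt$. The integrand is bounded independently of $\eps$, by Lemma \ref{conv} and the convergence beyond $h_0$. The length $t_*$ is bounded by Myers' theorem. Hence the volume tends to $0$ as $c\to\infty$.

If $a+2$ divides $c$, then a twist of $L^c\oplus\C^{a+1}$ has degree zero and is smoothly trivial, so $M_c\cong\Sph^2\times\CP^{a+1}$. If $c$ is even, then the real bundle $E\oplus\R$ is trivial, so the metric with two nuts lives on $\Sph^2\times\Sph^{2a+2}$.

(2) Take $a=1$ and two bolts. We obtain the $\Sph^2$-bundle over $\CP^1\times\CP^1$ associated with a circle bundle of Euler class $x_1+cx_2$, for suitable generators $x_1,x_2$ of the two factors. Its first Pontryagin class is $(x_1+cx_2)^2=2c\,x_1x_2$. By the Leray--Hirsch theorem, its homology is that of $\Sph^2\times\Sph^2\times\Sph^2$ and $x_1x_2$ is primitive. Novikov's theorem on the topological invariance of rational Pontryagin classes now shows that different $c>0$ give nonhomeomorphic manifolds.
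\end{proof}

\end{document}
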